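\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bP{{\mathbb P}}
\def\one{{\bf 1}}
\def\cB{{\cal B}}
\def\cD{{\cal D}}
\def\cH{{\cal H}}
\def\cN{{\cal N}}
\def\cP{{\cal P}}
\def\cR{{\cal R}}
\def\cZ{{\cal Z}}
\DeclareMathOperator{\card}{card}
\def\pro{\noindent{\bf Proof. }}

\begin{document}

\title{The rate of proximality for typical\\ interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{ABSTRACT}

\medskip

We study the inequality $|T^nx-T^ny|\le n^{-s}$, where $T$ is a typical
interval exchange transformation of genus $g\ge2$ and $(x,y)$ is a typical
pair of points. We show that the critical value of $s$, which is the
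proximality constant of Boshernitzan and Chaika, equals $1-1/\delta$, where
$\delta$ is a growth exponent attached to the Rauzy class. We prove that
$1+\theta_2\le\delta\le\theta_1+\dots+\theta_g$, the $\theta_i$ being the
Kontsevich--Zorich exponents, and that $\delta<2$. In genus two the critical
value is $1/4$ or $1/3$, according to the stratum.

\vskip 7mm

\section{Introduction}

For $d\ge2$ let $\Delta$ be the simplex of positive vectors
$\lambda\in\bR^d$ whose coordinates have sum $1$, and let $\bP$ be its
normalized Lebesgue measure. A permutation $\pi$ will be given by two
orderings of the letters $1,\dots,d$, called the top row and the bottom row.
We always assume $\pi$ to be irreducible. We cut $[0,1)$ into intervals
$I_\alpha$ of lengths $\lambda_\alpha$, placed as in the top row, and denote
by $T=T_{\lambda,\pi}$ the map which rearranges them as in the bottom row.
On $I_\alpha$ it is the translation by $(\Omega\lambda)_\alpha$, where
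$$
(\Omega\lambda)_\alpha=
\sum_{\beta\ \text{before}\ \alpha\ \text{at the bottom}}\lambda_\beta
\ -\sum_{\beta\ \text{before}\ \alpha\ \text{at the top}}\lambda_\beta .
$$
The matrix $\Omega$ is antisymmetric of rank $2g$, and $g$ is the genus of
$\pi$. We write $1=\theta_1>\theta_2\ge\dots\ge\theta_g>0$ for the
Kontsevich--Zorich exponents of the Rauzy class of $\pi$; the two strict
inequalities are due to Veech \cite{VeB} and Forni \cite{Fo}.

The approximation of a fixed point by an orbit of $T$ is well understood
\cite{BC,Ch,KM,Ma}, and for almost every $T$ the critical exponent is $1$, as
for rotations. We are concerned here with the approximation of two orbits by
each other, at equal times. Boshernitzan and Chaika \cite{BC} introduced for
this purpose the {\it proximality constant} $C_\psi(T)$. It is the supremum of
$0$ and of the numbers $s>0$ such that
$\liminf_{n\to\infty}n^s|T^nx-T^ny|=0$ for almost all $(x,y)$. They proved
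that $C_\psi(T)=0$ for almost every exchange of three intervals, a case in
which $g=1$. Our aim is to determine the typical value of $C_\psi$ when
$g\ge2$.

Rauzy--Veech induction attaches to almost every $\lambda$ a decreasing
sequence of intervals $I^{(k)}$. Follow a point of $I^{(k)}$ for a number of
steps not exceeding its return time to $I^{(k)}$, and record the vector in
$\bZ^d$ which counts its visits to $I_1,\dots,I_d$. Let $\cP_k$ be the finite
set of all the vectors so obtained, and let $H_k$ be the largest return time.

\begin{theorem}\label{thm1}
Let $\pi$ have genus $g\ge2$. There is a number $\delta$, depending only on
the Rauzy class of $\pi$, such that for almost every $\lambda\in\Delta$
$$
\lim_{k\to\infty}\frac{\log\card(\cP_k-\cP_k)}{\log H_k}=\delta.
\leqno{(1.1)}
$$
For almost every $\lambda$ and almost every $(x,y)\in[0,1)^2$ we have
$$
\liminf_{n\to\infty}\,n^s|T^nx-T^ny|=
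\begin{cases}0&\text{if }s<1-1/\delta,\\
\infty&\text{if }s>1-1/\delta.\end{cases}\leqno{(1.2)}
$$
In particular $C_\psi(T)=1-1/\delta$ for almost every $\lambda$.
\end{theorem}

For $s=0$ the vanishing in (1.2) follows from the theorem of Avila and Forni
\cite{AF} that $T$ is almost surely weakly mixing. Avila, Forni and Safaee
\cite{AFS} obtained a polynomial rate of weak mixing. This gives access to
small positive values of $s$, but not to the critical one. To our knowledge
the typical value of $C_\psi$ had not been found for any permutation of genus
at least two, nor was $C_\psi$ known to be almost everywhere constant. Note
that constancy is not a formal consequence of the ergodicity of Rauzy--Veech
induction, since inducing does not keep two orbits synchronous.

The next theorem locates $\delta$.

\begin{theorem}\label{thm2}
Let $\pi$ and $\delta$ be as in Theorem~\ref{thm1}. Then
$$
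1+\theta_2\le\delta\le\theta_1+\dots+\theta_g\quad\text{and}\quad\delta<2.
$$
Thus $\theta_2/(1+\theta_2)\le C_\psi(T)<1/2$ for almost every $\lambda$.
\end{theorem}

For $g\ge3$ we have no closed formula for $\delta$. In genus two, however,
the two bounds coincide.

\begin{corollary}
Let $\pi$ have genus two. For almost every $\lambda$ we have $C_\psi(T)=1/4$
if the stratum of $\pi$ is ${\cal H}(2)$, and $C_\psi(T)=1/3$ if it is
${\cal H}(1,1)$, marked points being ignored. These are in particular the
values for the permutations $(4\,3\,2\,1)$ and $(5\,4\,3\,2\,1)$ respectively.
\end{corollary}

\pro Here $\delta=1+\theta_2$, and by a theorem of Bainbridge \cite{Ba} the
exponent $\theta_2$ equals $1/3$ and $1/2$ respectively. \qed

\medskip

The bound $1/2$ cannot be lowered uniformly in the permutation.

\begin{corollary}
The typical proximality constant for the permutation reversing $d$ intervals
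tends to $1/2$ as $d\to\infty$.
\end{corollary}

\pro These permutations correspond to the hyperelliptic components, for which
$\theta_2\to1$ by the work of Yu and of Eskin, Kontsevich, M\"oller and
Zorich; see \cite{EKMZ}. \qed

\medskip

The proof rests on the following reformulation. Suppose that two points lie
in a high tower of the induction. Their orbits through the tower meet a
smaller base simultaneously when the difference of their floor numbers has
the form $h\cdot v$. Here $h$ is the vector of return times to that base, and
$v$ belongs to a difference set determined by the later steps of the
induction. We show that $h$ is spread over the points of a lattice of rank
$2g$, and we bound, on average over $h$, the number of coincidences
$h\cdot v=h\cdot v'$. This is an arithmetical version of Kaufman's proof
\cite{Ka} of Marstrand's projection theorem. It gives a set of pairs whose
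measure is bounded below independently of the scale, and the ergodicity of
$T\times T$ turns this into full measure. We cannot afford to lose even a
logarithm in the estimate, and most of the work goes into avoiding such a
loss.

Section~2 sets up the induction and defines $\delta$. Sections~3 and~4 contain
the geometrical and the counting lemmas. The lower bound for the measure is
stated in Section~5 and its proof is completed in Section~6. The two theorems
are deduced in Section~7.

\section{Renormalization and the exponent $\delta$}

Throughout, $g\ge2$ and $|\cdot|$ is the euclidean norm. Let $V$ be the image
of $\Omega$, and $v\mapsto\bar v$ the orthogonal projection of $\bR^d$ onto
$V$; its kernel is $\ker\Omega$. The lattice $L=V\cap\bZ^d$ has rank $2g$, and
its dual in $V$ is the projection $L^*$ of $\bZ^d$. We put
$\one=(1,\dots,1)^t$. Implied constants may depend on $\pi$, on the choices
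made in this section, and on the parameter $K$ when it is present.

We refer to \cite{VeA,Yo} and to Sections 3 and 4 of \cite{AGY} for the
following facts. Let $\alpha$ and $\beta$ be the last letters of the top and
bottom rows. A top arrow of the Rauzy diagram moves $\beta$ to the place
following $\alpha$ in the bottom row, and carries the substitution
$\beta\mapsto\beta\alpha$. A bottom arrow moves $\alpha$ to the place following
$\beta$ in the top row, and carries the substitution
$\alpha\mapsto\beta\alpha$. Each vertex is the end of exactly one arrow of each
type. To a path $w$ there corresponds a substitution $\sigma_w$, with
$\sigma_{ww'}=\sigma_w\circ\sigma_{w'}$. For a word $u$ let $[u]\in\bZ^d$ count
its letters. Let $A_w\in SL(d,\bZ)$ have the columns $[\sigma_w(\alpha)]$, and
put
$$
h(w)=A_w^t\one,\qquad \|w\|=\max_\alpha h_\alpha(w).
$$
If the path of $\lambda$ begins with $w$, then $T$ induces on an interval
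$I^w$ an exchange with lengths $A_w^{-1}\lambda$. Its interval labelled
$\alpha$ has itinerary $\sigma_w(\alpha)$ until it returns to $I^w$, and is the
base of a tower of $h_\alpha(w)$ floors, which we number from $0$. These towers
partition $[0,1)$.

For a loop $w$ at $\pi$ we have $A_w^t\Omega A_w=\Omega$, and $A_w$ is the
identity on $\ker\Omega$ (\cite{Yo}, Section 7). Hence $A_w$ induces an
automorphism $\bar A_w$ of $L^*$, and
$$
h(w)\in\one+L.\leqno{(2.1)}
$$

Let $\Theta=\Theta_\pi$ be the open cone of those $\tau\in\bR^d$ whose sums over
the proper initial segments are positive for the top row and negative for the
bottom row. For $\tau\in\Theta$ the vector $-\Omega\tau$ is positive and bounds
all these sums, so that $|\tau|\ll|\Omega\tau|$. If $w$ leads from $\pi$ to
$\pi'$ then $A_w^{-1}\Theta_\pi\subset\Theta_{\pi'}$, and the sign of the sum of
the coordinates of $A_w^{-1}\tau$ gives the type of the last arrow. Consequently,
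if $w,w'$ are loops at $\pi$ and $A_w^{-1}\Theta$ meets $A_{w'}^{-1}\Theta$,
then one of the loops is a final segment of the other.

There is a loop $\gamma_0$ at $\pi$ which is strongly positive \cite{AGY}. This
means that $A_{\gamma_0}$ has positive entries and that $A_{\gamma_0}^{-1}$ maps
$\overline\Theta\setminus\{0\}$ into $\Theta$. We may suppose that $\gamma_0$
ends with a bottom arrow. The closed cone
$-\Omega A_{\gamma_0}^{-1}\overline\Theta$ is mapped into itself by
$A_{\gamma_0}^t$. It therefore contains the unit Perron eigenvector $h^*$ of
that matrix, and so $h^*=-\Omega\tau^*$ with $\tau^*\in\Theta$. Put
$C_1=1/\min_\alpha h^*_\alpha$. Fix a closed ball $\cB\subset\Theta$ centred at
$\tau^*$, and a positive $\eta<1/(2C_1)$ such that
$$
\cH=\{h\in V:|h-h^*|\le\eta\}
$$
lies in the interior of $-\Omega\cB$ in $V$.

Let $\ell_t$ and $\ell_b$ be the shortest loops at $\pi$ made of top arrows
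only and of bottom arrows only. Put $\gamma=\ell_t^{\,j}\ell_b\gamma_0^k$. We
take $k$ so large that
$$
\Big|\frac{A_\gamma^tx}{|A_\gamma^tx|}-h^*\Big|\le\frac\eta{10}
\quad\text{for all nonnegative }x\ne0,\leqno{(2.2)}
$$
and then $j$ so large that two occurrences of $\gamma$ in a path cannot
overlap. A {\it return loop} is a loop at $\pi$ which contains $\gamma$ exactly
once, at its end. An {\it admissible loop} is a concatenation of return loops.
The path of almost every $\lambda$ is a sequence $a_1a_2\cdots$ of return loops,
and we write $w_{i,j}=a_{i+1}\cdots a_j$. Let $\cR\lambda\in\Delta$ be
proportional to $A_{a_1}^{-1}\lambda$. The projective map $A_\gamma$ conjugates
$\cR$ to the first return map studied in Section~4 of \cite{AGY}. Thus $\cR$
preserves an ergodic probability measure whose density is bounded above and
below, and $\log\|a_1\|$ is integrable (\cite{AGY}, Theorem 4.7).

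Let $w,w'$ be admissible. Then (2.2) holds with $w$ in place of $\gamma$, so
that
$$
h_\alpha(w)\asymp\|w\|,\qquad |I^w|\asymp\|w\|^{-1},\qquad
\|ww'\|\asymp\|w\|\,\|w'\|.
$$
As $A_{w'}$ is positive, $\|ww'\|/\|w\|$ exceeds a constant greater than $1$.
Let $\Delta_w$ be the set of $\lambda$ whose path begins with $w$. The
projective map $A_w:\Delta\to\Delta_w$ has Jacobian $(h(w)\cdot x)^{-d}$ at
$x$. Hence, if $w$ consists of $n$ return loops,
$$
\bP(\Delta_w\cap\cR^{-n}Y)\asymp\|w\|^{-d}\,\bP(Y)
\asymp\bP(\Delta_w)\,\bP(Y)\leqno{(2.3)}
$$
for all measurable $Y$. There is $\chi>0$ such that almost surely
$\|w_{0,n}\|=e^{\chi n+o(n)}$ and $\|a_n\|=e^{o(n)}$.

For any path $w$ let $\cP(w)$ be the set of vectors $[u]$, where $u$ is a
prefix, possibly empty or entire, of one of the words $\sigma_w(\alpha)$. Put
$$
\cD(w)=\cP(w)-\cP(w),\qquad\cZ(w)=\cD(w)-\cD(w).
$$
We have
$$
A_w\cP(w')\subset\cP(ww')\subset\cP(w)+A_w\cP(w').\leqno{(2.4)}
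$$

\begin{proposition}\label{delta}
The limit $(1.1)$ exists almost surely, and is a constant $\delta\in[1,2]$
depending only on the Rauzy class. Moreover, for fixed $0<t<1$ and
$j=\lfloor tn\rfloor$ we have almost surely
$$
\card\cD(w_{j,n})\le e^{\delta(1-t)\chi n+o(n)}.
$$
\end{proposition}

\pro By (2.4) the function $f_n=\log\card\cD(w_{0,n})$ is subadditive, and
$\|w\|\le\card\cD(w)\ll\|w\|^2$. By Kingman's theorem $f_n/n$ converges, almost
surely and in mean, to a constant $\delta\chi$ with $1\le\delta\le2$. Each word
$\sigma_w(\alpha)$ occurs in some $\sigma_{ww'}(\beta)$, so that
$\card\cD(w)\le d^2\card\cD(ww')$. The convergence therefore extends to all
initial segments of the path, which gives (1.1). By (2.4) the limit is
unchanged when the first arrow is deleted, so it depends only on the Rauzy
class.

For the last assertion, cut $w_{j,n}$ into pieces of $k$ return loops and two
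shorter ends, and average over the $k$ ways of doing so. By Birkhoff's theorem
$\log\card\cD(w_{j,n})$ is at most $(n-j)/k$ times the mean of $f_k$, plus
$o(n)$. Now let $k\to\infty$. \qed

\medskip

Part (ii) of the next lemma is a form of Zorich's bound for the deviation of
ergodic sums \cite{Zo}.

\begin{lemma}\label{osel}
For almost every $\lambda$ the following hold as $n\to\infty$.

{\rm(i)} $\card\cD(w_{0,n})\le\|w_{0,n}\|^{\theta_1+\dots+\theta_g}e^{o(n)}$.

{\rm(ii)} If $z\in\cZ(w_{0,n})$ and $h(w)\cdot z=0$ for some admissible loop
$w$, then $|z|\le\|w_{0,n}\|^{\theta_2}e^{o(n)}$, uniformly in $w$.

{\rm(iii)} Uniformly for $0\le i\le j<n$, there are at most $e^{o(n)}$ vectors
$z\in\cZ(w_{j,n})$ such that $A_{w_{i,j}}z\in\cZ(w_{i,j})+\ker\Omega$.
\end{lemma}

\pro Write $A_{i,j}=A_{w_{i,j}}$, and apply the theorem of Oseledets on the
natural extension of $\cR$. We get splittings
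$\bR^d=\bigoplus_\theta F_\theta(j)$, where $\theta$ takes the values
$\pm\theta_1,\dots,\pm\theta_g$ and, if $d>2g$, the value $0$. They satisfy
$A_{i,j}F_\theta(j)=F_\theta(i)$ and $\ker\Omega\subset F_0(j)$. Uniformly for
$0\le i\le j\le n$, the associated projections have norm $e^{o(n)}$, and
$$
|A_{i,j}x|=e^{\theta\chi(j-i)+o(n)}|x|\quad\text{for }x\in F_\theta(j).
$$
The line $F_1(0)$ is spanned by $\lambda$, since
$|A_{0,n}^{-1}\lambda|\asymp\|w_{0,n}\|^{-1}$. By (2.4) every element of
$\cZ(w_{i,j})$ can be written as
$$
\sum_{i\le l<j}A_{i,l}\,x_l\quad\text{with }|x_l|\le e^{o(n)},
\leqno{(2.5)}
$$
except when $i=j$, in which case it is bounded.

It follows that the component in $F_\theta(0)$ of an element of
$\cZ(w_{0,n})$ has norm at most $e^{\max(\theta,0)\chi n+o(n)}$. Counting the
integer points in such a box gives (i). It also follows that such an element
has the form $z=t\lambda+z'$ with $|z'|\le e^{\theta_2\chi n+o(n)}$. The
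coordinates of $h(w)$ are comparable to one another, so $h(w)\cdot z=0$ implies
$|t|\ll|z'|$. This gives (ii).

In (iii), the first condition and (2.5) bound by $e^{o(n)}$ the components of
$z$ in the spaces $F_\theta(j)$ with $\theta\le0$. By the second condition $z$
is congruent to $\sum A_{l,j}^{-1}x_l$ modulo $\ker\Omega$, which gives the
same bound for $\theta>0$. Hence $|z|\le e^{o(n)}$. \qed

\section{The geometry of the difference sets}

For an admissible loop $w$ let $E(w)\subset L^*$ be the set of projections of
the vectors $[u]-[u']$, where $u$ and $u'$ are prefixes of $\sigma_w(1)$ which
are followed by the letter $1$. These sets satisfy an inclusion in the
direction opposite to (2.4), namely
$$
E(ww')\supset E(w)+\bar A_wE(w').\leqno{(3.2)}
$$
Let $\Gamma:[0,J]\to V$ be the polygonal line through the projections of the
vectors $[u]$, for all prefixes $u$ of $\sigma_w(1)$, parametrized so that
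$h^*\cdot\Gamma(t)=t$. Then $J\asymp\|w\|$, and $\Gamma$ is $C_1$-Lipschitz.
For $|t|\le J$ put
$$
\Sigma_t=\{\Gamma(r+t)-\Gamma(r):r,\ r+t\in[0,J]\},\qquad
\phi(t)=\operatorname{diam}\Sigma_t.
$$
The set $\Sigma_t$ is connected and lies in the hyperplane $h^*\cdot v=t$. Each
of its points is within $C_1|t-t'|$ of $\Sigma_{t'}$. The union $\Sigma$ of the
$\Sigma_t$ contains $E(w)$. If $a$ is the first return loop of $w$, then
$\sigma_w(1)$ is a concatenation of words $\sigma_a(\alpha)$, all containing
the letter $1$. Hence every point of $\Sigma$ is within $O(\|a\|)$ of $E(w)$.
We call $w$ {\it $K$-regular} if $\|a\|\le K$.

The connectedness of such slices, combined with a second expanding direction,
was used by Kenyon, Sadun and Solomyak \cite{KSS} to study topological mixing
for substitutions on two letters.

\begin{lemma}\label{cover}
Let $w=w_{0,n}$. Almost surely the projection of $\cD(w)$ is covered by
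$e^{o(n)}$ translates of $E(w)$, and $\card E(w)=\|w\|^\delta e^{o(n)}$.
\end{lemma}

\pro Each $\sigma_w(\alpha)$ is a concatenation of at most $\|a_n\|$ words
$\sigma_{w_{0,n-1}}(\beta)$, and all of these occur in $\sigma_w(1)$. The
projection of $\cD(w)$ is therefore covered by $(d\|a_n\|)^2$ translates of
$\Sigma\cap L^*$, whence the first assertion. By Lemma~\ref{osel}(iii) with
$i=j=0$, the projection has fibres of cardinality $e^{o(n)}$ on $\cD(w)$. The
second assertion follows. \qed

\begin{lemma}\label{osc}
Let $0<\theta<\theta_2$ and $w=w_{0,n}$. Almost surely, for all large $n$, the
set of $t\in[0,J/2]$ with $\phi(t)>\|w\|^\theta$ has measure at least $J/8$.
\end{lemma}

\pro Put $\rho=\|w\|^\theta$, and suppose the contrary. Then every
$t\in[J/4,J/2]$ is a sum of two nonnegative numbers $t_1,t_2$ at which
$\phi\le\rho$. Since $\Sigma_t\subset\Sigma_{t_1}+\Sigma_{t_2}$, we get
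$\phi(t)\le2\rho$. For $0\le t\le J/4$ we have
$\Sigma_t\subset\Sigma_{t+J/4}-\Sigma_{J/4}$, because an interval of length $t$
in $[0,J]$ can be prolonged by $J/4$ on one side. So $\phi\le4\rho$ on
$[0,J/2]$.

The function $G(t)=\Gamma(t)-t\Gamma(J)/J$ thus satisfies
$$
|G(r+t)-G(r)-G(t)|\le4\rho\qquad(0\le t\le J/2,\ 0\le r\le J-t).
$$
Taking $r=t$ gives $|G|\le\frac12\max|G|+2\rho$ on $[0,J/2]$. Taking $r=J-t$
then gives $|G|\le\frac12\max|G|+6\rho$ everywhere. Hence $\Gamma$ stays within
$12\rho$ of a line through the origin. The projected columns of
$A_{w_{0,n-1}}$ belong to $\Sigma$, so they are within $24\rho$ of that line.
The second singular value of the restriction of $A_{w_{0,n-1}}^t$ to $V$ is
then $O(\rho)$. But it equals $\|w\|^{\theta_2}e^{o(n)}$, a contradiction for
large $n$. \qed

\begin{corollary}\label{lower}
We have $\delta\ge1+\theta_2$.
\end{corollary}

\pro There are $\gg\|w\|$ values of $t$, at mutual distance at least $1$, for
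which the connected set $\Sigma_t$ has diameter exceeding $\|w\|^\theta$. Hence
$\card E(w)\gg\|w\|^{1+\theta}$, with a constant depending on $a_1$. \qed

\medskip

We denote by $U(v,x)$ the closed ball of centre $v$ and radius $x$ in $V$.

\begin{lemma}\label{sep}
Let $w$ be $K$-regular, and let $S\subset E(w)$ be a set whose points are at
mutual distance at least $\rho>0$. Then for $v\in V$ and $x\ge\rho$,
$$
\card(S\cap U(v,x))\ll\rho^{-2}\card(E(w)\cap U(v,2x))+x/\rho.
$$
\end{lemma}

\pro We may suppose that $\rho$ is large in terms of $K$, and that $S$ has at
least two points, so that $\rho\le2C_1J$. Divide $[-J,J]$ into intervals of
length between $\rho/(20C_1)$ and $\rho/(10C_1)$, and sort the points
$y\in S$ according to the interval containing $h^*\cdot y$. The intervals
receiving only one point contribute $O(x/\rho)$.

Suppose that an interval $Y$ receives $y$ and another point of $S$. For
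$t\in Y$ the set $\Sigma_t$ passes within $\rho/10$ of both. Being connected,
it meets every sphere about $y$ of radius between $\rho/10$ and $\rho/4$. So
the image of $\Sigma\cap U(y,\rho/4)$ under the Lipschitz map
$y'\mapsto(h^*\cdot y',|y'-y|)$ contains a rectangle of area $\gg\rho^2$.
Consequently $U(y,\rho/3)$ contains $\gg\rho^2$ points of $E(w)$. These balls
are disjoint, and they lie in $U(v,2x)$ when $y\in U(v,x)$. \qed

\medskip

For a finitely supported probability measure $\nu$ on $L^*$, let
$\|\nu\|_\infty$ be its largest atom. Let $\tilde\nu$ be the law of $v-v'$,
where $v$ and $v'$ are independent with law $\nu$. Note that
$\|\tilde\nu\|_\infty\le\|\nu\|_\infty$. We put
$$
\cN=\{z\in L^*\setminus\{0\}:|h^*\cdot z|\le\eta|z|/2\},\qquad
I(\nu)=\sum_{z\in\cN}\frac{\tilde\nu(z)}{|z|}.
$$

\begin{lemma}\label{base}
Let $w$ be $K$-regular and $\rho\ge1$. Suppose that $\phi>2\rho$ on a subset of
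$[0,J]$ of measure at least $J/8$. Then there is a probability measure $\nu$ on
$E(w)$, all of whose atoms are $\asymp(\rho\|w\|)^{-1}$, such that
$I(\nu)\ll\|w\|^{-1}$.
\end{lemma}

\pro Choose $\asymp J$ numbers $t$ in that subset, at mutual distance at least
$1$. The set $\Sigma_t$ contains $\Gamma(t)$. For every integer $r\in[0,\rho]$
it therefore contains a point at distance $r$ from $\Gamma(t)$, and we choose
$v(t,r)\in E(w)$ within $O(1)$ of this point. Let $\nu$ be the image of the
uniform measure on the pairs $(t,r)$. For $z=v(t,r)-v(t',r')$ we have
$$
h^*\cdot z=t-t'+O(1),\quad |r-r'|\ll|z|+1,\quad |z|\le C_1|t-t'|+O(\rho).
$$
By the first two relations, for given $(t,r)$ and $x\ge1$ there are $O(x^2)$
pairs $(t',r')$ with $|z|\le x$. This gives the size of the atoms, and
$\tilde\nu(U(0,x))\ll x^2/(\rho J)$. Since $\eta C_1<1$, the first and third
relations show that $z\in\cN$ implies $|t-t'|\ll\rho$, and so $|z|\ll\rho$.
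Summing over dyadic $x\ll\rho$ we get $I(\nu)\ll1/J$. \qed

\section{Some counting and averaging estimates}

We first bound the number of loops with given heights. The vector $\one$ need
not belong to $-\Omega\Theta$, or even to $V$, so we use a discrete variant of
the zippers of Veech \cite{VeA}.

\begin{lemma}\label{heights}
For any $h$, the number of loops $w$ at $\pi$ with $h(w)=h$ is
$O(|h|^{d-2g})$.
\end{lemma}

\pro Append a symbol $*$ to both rows. For a letter $i$ let $i^+$ and $i_+$ be
its successors in the top and the bottom row. Along a path starting at $\pi$ we
define integers $\xi_i\ge0$ and $\zeta_i\ge1$ with $\xi_i+\zeta_i=h_i$, and
integers $\xi_*=-\zeta_*$. Initially $\xi_i=0$, $\zeta_i=1$ and $\xi_*=0$. Let
$\alpha,\beta$ be the last letters of the top and bottom rows. At a top arrow,
$\zeta_*$ takes the old value of $\zeta_\beta$, and $\zeta_\beta$ is increased by
$h_\alpha$. At a bottom arrow, $\xi_*$ takes the old value of $\xi_\alpha$, and
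$\xi_\alpha$ is increased by $h_\beta$. Put
$$
r_i=h_i-\xi_{i^+}-\zeta_{i_+}.
$$
Initially $r_\beta=1$ and the other $r_i$ vanish.

Consider a top arrow. In terms of the old quantities and the old successors,
the new values of $r_\alpha$ and $r_\beta$ are
$$
h_\alpha+\zeta_\beta-(\zeta_\beta+h_\alpha)=0
\quad\text{and}\quad
h_\beta+h_\alpha-\xi_{\beta^+}-\zeta_{\alpha_+}=r_\alpha+r_\beta.
$$
This holds also when $\alpha_+=\beta$. The other $r_i$ do not change, since the
new $\zeta_*$ is the old $\zeta_\beta$. Bottom arrows are symmetric. Thus $r$
is always a standard basis vector.

After a top arrow we have $\zeta_{\alpha_+}>h_\alpha$, where $\alpha$ is the
current last letter of the top row. After a bottom arrow we have
$\zeta_{\alpha_+}\le h_\alpha$, because $\xi_*\ge0$ and $r_\alpha\ge0$. So the
final vertex and the numbers $\xi_i,\zeta_i$ determine the last arrow, which
can then be undone. Repeating this until the heights equal $\one$, we recover
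the path.

Now take two loops with the same $h$ and the same $r$. Let $y$, indexed by the
letters and $*$, be the difference of their vectors $\xi$. The difference of
their vectors $\zeta$ is $-y$, and so $y_{i^+}=y_{i_+}$ for every letter $i$.
The first letters of the two rows never change and are never last in their
rows, so $y$ vanishes at both of them. Put $k_i=y_{i^+}-y_i$. Then $y_i$ is the
sum of the $k_j$ over the letters preceding $i$, in either row. Hence $k$
determines $y$, and $\Omega k=0$. Since $k$ is integral and $|k|\ll|h|$, there
are $O(|h|^{d-2g})$ possibilities. \qed

\medskip

For $X>1$ let $W(X)$ be the set of admissible loops $a_1\cdots a_n$ with
$\|a_1\cdots a_{n-1}\|<X\le\|a_1\cdots a_n\|$. The sets $\Delta_w$, $w\in W(X)$,
partition $\Delta$ up to a null set. Let $W(X,K)$ consist of the $K$-regular
loops $w\in W(X)$ with $\|w\|\le KX$.

\begin{lemma}\label{stop}
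The total measure of the sets $\Delta_w$, $w\in W(X)\setminus W(X,K)$, tends to
$0$ as $K\to\infty$, uniformly in $X$.
\end{lemma}

\pro For each $\lambda$, only $O(1)$ of the numbers $\|w_{0,n}\|$ lie in a given
interval $[2^{-i-1}X,2^{-i}X)$. By (2.3) the measure in question is therefore
$\ll\sum_{i\ge0}\bP(\|a_1\|>2^iK)$. This tends to $0$ because $\log\|a_1\|$ is
integrable. \qed

\medskip

For a measure $\nu$ as in Section~3 put
$$
Q(\nu,h)=\tilde\nu\{z:|h\cdot z|\le1\},\qquad Q(\nu)=\int_\cH Q(\nu,h)\,dh.
$$
Cutting $\bR$ into unit intervals and applying the Cauchy--Schwarz inequality,
we get
$$
\tilde\nu\{z:|h\cdot z-t|\le x\}\ll x\,Q(\nu,h)\qquad(t\in\bR,\ x\ge1).
\leqno{(4.1)}
$$
For any further probability measure $\mu$ on $L^*$ we have
$$
Q(\mu*\nu)\ll Q(\nu)\quad\text{and}\quad I(\nu)\ll Q(\nu).\leqno{(4.2)}
$$
The first inequality follows from (4.1). For the second, note that if $z\in\cN$
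then $z^\perp$ passes within $\eta/2$ of $h^*$, so that
$\{h\in\cH:|h\cdot z|\le1\}$ has volume $\gg1/|z|$.

\begin{lemma}\label{average}
For all sufficiently large $X$, and all $\nu$,
$$
\sum_{w\in W(X,K)}\bP(\Delta_w)\,Q(\bar A_w\nu)\ll
\frac{I(\nu)}X+\|\nu\|_\infty.
$$
\end{lemma}

\pro The image of Lebesgue measure on $\cB$ under $-\Omega$ has a density which
is bounded below on $\cH$. Since $A_w^t\Omega=\Omega A_w^{-1}$ and
$\det A_w=1$,
$$
Q(\bar A_w\nu)=\int_\cH Q(\nu,A_w^th)\,dh
\ll\int_{A_w^{-1}\cB}Q(\nu,-\Omega\tau)\,d\tau.
$$
The sets $A_w^{-1}\cB$ overlap boundedly. Indeed, if those of $w$ and $w'$ meet,
then $w=w''w'$, say, and $A_{w''}^t$ maps a point of the compact set
$-\Omega\cB$ of positive vectors into that set. This bounds $\|w''\|$, and hence
the length of $w''$.

By (2.2), for $\tau\in A_w^{-1}\cB$ the vector $-\Omega\tau$ lies in the set $Y$
of those $h\in V$ for which $|h|\asymp X$ and $h/|h|$ is within $\eta/10$ of
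$h^*$. Also $|\tau|\ll X$, and $\bP(\Delta_w)\ll X^{-d}$. Integrating first
along $\ker\Omega$, we bound the sum in the lemma by a constant times
$$
X^{-2g}\int_YQ(\nu,h)\,dh
=X^{-2g}\sum_z\tilde\nu(z)\operatorname{vol}\{h\in Y:|h\cdot z|\le1\}.
$$
The term $z=0$ is $O(\|\nu\|_\infty)$. For $z\ne0$ the volume is
$O(X^{2g-1}/|z|)$, and for large $X$ it vanishes unless $z\in\cN$. \qed

\medskip

Finally we need a diophantine property of the translation vector
$\omega=\Omega\lambda\in V$. Put $\kappa=1/(2g)$.

\begin{lemma}\label{dioph}
For almost every $\lambda$ there is $c>0$ with the following properties, for
every admissible initial segment $w$ of the path of $\lambda$.

{\rm(i)} $|\omega\cdot z|\ge c|z|^{-2g}$ for all nonzero $z\in L^*$.

{\rm(ii)} $|\omega\cdot(v-v')|\le4$ for all $v,v'\in E(w)$.

{\rm(iii)} Two distinct points of $E(w)$ which are congruent modulo $qL^*$,
where $q$ is a positive integer, are at distance at least $cq^{1+\kappa}$.
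\end{lemma}

\pro The linear form $\lambda\mapsto\Omega\lambda\cdot z$ has norm $\asymp|z|$.
So $|\omega\cdot z|<|z|^{-2g}$ has probability $O(|z|^{-2g-1})$, and (i)
follows from the Borel--Cantelli lemma. If $u$ is a prefix of length $k$ of
$\sigma_w(1)$, then $\omega\cdot[u]=T^kx-x$ for a suitable $x$, which gives
(ii). If $v-v'=qz\ne0$, then (i) and (ii) give $|z|\ge(cq/4)^\kappa$. This
proves (iii), after decreasing $c$. \qed

\section{A uniform lower bound for the measure}

The following estimate is the main step towards Theorem~\ref{thm1}. What
matters in it is that $c$ does not depend on $N$.

\begin{theorem}\label{estimate}
Let $0<s<1-1/\delta$ and $\varepsilon>0$. There is $c>0$ such that for every
sufficiently large $N$ the following holds for all $\lambda$ outside a set of
measure at most $\varepsilon$: the set of pairs $(x,y)$ satisfying
$$
|T^kx-T^ky|\le N^{-s}\quad\text{for some }k\text{ with }cN\le k\le N/c
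$$
has Lebesgue measure at least $c$.
\end{theorem}

In this section we fix the parameters and construct a measure on a difference
set. In the next we project it.

Choose integers $p$, $f$ and $b$, in this order, with
$$
p\theta_2>2,\qquad f=(p+1)/\kappa,\qquad b(\delta-1)>2f.
$$
Let $m$ be a large integer, and let $B$ be a real parameter tending to infinity.
Put
$$
X_1=B^b,\quad X_2=\dots=X_m=B,\quad X_{m+1}=B^p,\qquad
M_i=X_i\cdots X_{m+1},
$$
$$
M=M_1,\qquad H=(X_1\cdots X_m)^{\delta-1},\qquad
N=HM=(X_1\cdots X_m)^\delta B^p.
$$
As $m\to\infty$ we have $\log H/\log N\to1-1/\delta$, so we may suppose that
$H\ge BN^s$. In an expression $B^{O(1)}$ the exponent is understood to be
bounded {\it independently of $m$}. We take $m$ so large that the finitely many
such expressions met below are at most $H^\kappa$, and that
$(m-1)(\delta-1)\ge b$.

We say that a statement holds {\it for most $\lambda$} if, for each
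$\varepsilon>0$ and all large $B$, it holds outside a set of measure at most
$\varepsilon$. Implied constants may then depend on $\varepsilon$ and $m$, but
not on $B$ or $\lambda$.

Cut the path of $\lambda$ into successive loops $w_i\in W(X_i)$,
$1\le i\le m+1$, and put $w=w_1\cdots w_{m+1}$. By (2.3) the joint law of the
$w_i$ is comparable to the product of the laws $\bP(\Delta_{w_i})$. By
Lemma~\ref{stop}, for most $\lambda$ all the $w_i$ lie in $W(X_i,K)$, with
$K\ll1$. Then $\|w\|\asymp M$, and $w$ consists of $O(\log B)$ return loops.
Thus the almost sure statements of Sections 2 to 4 hold, for most $\lambda$, for
$w$ and for each $w_i$, with $B^{o(1)}$ in place of $e^{o(n)}$ and with $c\gg1$
in Lemma~\ref{dioph}. Let $\mu_i$ be the uniform probability measure on
$E(w_i)$.

\begin{proposition}\label{measure}
For most $\lambda$ there is a probability measure $\nu$ on $E(w)$, of the form
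$\nu=\mu_1*\nu'$, such that
$$
\|\nu\|_\infty\le1/N,\qquad I(\nu)\ll1/M,\leqno{(5.1)}
$$
and, for all $x\ge1$,
$$
\|\nu\|_\infty\int\card(E(w)\cap U(v,x))\,d\nu(v)\ll B^{2p+1}x/M.
\leqno{(5.2)}
$$
\end{proposition}

\pro Since $p\theta_2>2$, Lemma~\ref{osc} allows us, for most $\lambda$, to
apply Lemma~\ref{base} to $w_{m+1}$ with $\rho=B^2$. Let $\nu_{m+1}$ be the
resulting measure, chosen as a function of $w_{m+1}$ and $B$ only. Define
$$
\nu_i=\mu_i*\bar A_{w_i}\nu_{i+1}\quad(i=m,\dots,1),\qquad\nu=\nu_1.
$$
By (3.2), $\nu_i$ is supported in $E(w_i\cdots w_{m+1})$.

By Lemma~\ref{osel}(iii), a point has at most $B^{o(1)}$ representations as
$y+\bar A_{w_i}v$ with $y\in E(w_i)$ and $v$ in the support of $\nu_{i+1}$.
Together with Lemma~\ref{cover} this shows that, for most $\lambda$, every atom
of $\nu_i$ has mass
$$
(X_i\cdots X_m)^{-\delta}B^{-p-2+o(1)}.\leqno{(5.3)}
$$
For $i=1$ we get the first inequality in (5.1). We also get
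$$
\|\nu_{i+1}\|_\infty\le1/M_i\qquad(1\le i\le m),\leqno{(5.4)}
$$
where the case $i=1$ uses $(m-1)(\delta-1)\ge b$.

We have $I(\nu_{m+1})\ll1/M_{m+1}$. Suppose that $I(\nu_{i+1})\ll1/M_{i+1}$ for
most $\lambda$. This inequality and (5.4) are conditions on
$w_{i+1},\dots,w_{m+1}$ alone. Fix these loops, subject to the two conditions,
and average over $w_i\in W(X_i,K)$. By Lemma~\ref{average} the average of
$Q(\bar A_{w_i}\nu_{i+1})$ is $O(1/M_i)$. By Markov's inequality and (4.2),
$$
I(\nu_i)\ll Q(\nu_i)\ll1/M_i
$$
for most $\lambda$. After $m$ steps we obtain $Q(\nu)\ll1/M$ and the second
inequality in (5.1).

It remains to prove (5.2). The set $\cD(w_{m+1})$ has $O(B^{2p})$ elements. By
(2.4), and Lemma~\ref{cover} applied to $w_1,\dots,w_m$, the set $E(w)$ is
covered by the translates of the support of $\nu$ by a set $Y$ of
$B^{2p+o(1)}$ vectors. By (5.3) the atoms of $\nu$ are equal up to a factor
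$B^{o(1)}$. The left side of (5.2) is therefore at most
$B^{o(1)}\sum_{y\in Y}\tilde\nu(U(y,x))$. Choose $h\in\cH$ with
$Q(\nu,h)\ll1/M$. Then (4.1) gives $\tilde\nu(U(y,x))\ll x/M$, and (5.2)
follows. \qed

\section{End of the proof of Theorem~\ref{estimate}}

For each $v\in E(w)$ choose a vector $\hat v=[u]-[u']$ projecting to $v$, with
$u,u'$ proper prefixes of $\sigma_w(1)$. We now place in front of $w$ an
independent loop $w_0$ with $\|w_0\|\asymp H$.

\begin{proposition}\label{collide}
Let $K$ be fixed. For most $\lambda$ the measure $\nu$ of
Proposition~\ref{measure} satisfies
$$
\sum_{w_0\in W(H,K)}\bP(\Delta_{w_0})\;
(\nu\otimes\nu)\{(v,v'):h(w_0)\cdot\hat v=h(w_0)\cdot\hat v'\}\ll\frac1N.
$$
\end{proposition}

\pro For a pair $(v,v')$ put $z=v-v'$ and $\hat z=\hat v-\hat v'$. Let
$\psi(v,v')$ be the sum of $\bP(\Delta_{w_0})$ over those $w_0\in W(H,K)$ for
which $h(w_0)\cdot\hat z=0$. We have to bound the integral of $\psi$ with
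respect to $\nu\otimes\nu$. The pairs with $z=0$ contribute at most $1/N$, by
(5.1). By Lemma~\ref{osel}(ii) and Corollary~\ref{lower}, $\psi$ vanishes
unless
$$
|z|\le|\hat z|\le M^{\theta_2}B^{o(1)}\le R:=HB^{p+1}.
$$
We consider from now on only pairs with $z\ne0$ and $\psi\ne0$.

Let $q(z)$ be the largest integer $q$ with $z\in qL^*$. The lattice
$L_z=L\cap z^\perp$ has rank $2g-1$ and covolume $\asymp|z|/q(z)$. By
Minkowski's second theorem its successive minima $l_1\le\dots\le l_{2g-1}$ have
product $\asymp|z|/q(z)$. By (2.3) and Lemma~\ref{heights}, the loops $w_0$ with
a given value of $h(w_0)$ have total weight $O(H^{-2g})$. By (2.1), two such
values orthogonal to $\hat z$ differ by a vector of $L_z$ of norm $O(H)$. Hence
$$
\psi(v,v')\ll H^{-2g}\prod_{i=1}^{2g-1}\Big(1+\frac H{l_i}\Big).
$$
Call $z$ {\it exceptional} if $l_{2g-1}>H$. Then
$$
\psi\ll\frac1{H^2}\ \text{ if $z$ is exceptional},\qquad
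\psi\ll\frac{q(z)}{H|z|}\ \text{ otherwise}.\leqno{(6.1)}
$$

\smallskip
\noindent i) {\it Exceptional vectors.} For these,
$l_1\cdots l_{2g-2}\ll R/H=B^{p+1}$. So $z$ is orthogonal to $2g-2$ independent
vectors of $L$ of norm $B^{O(1)}$. It therefore lies in one of $B^{O(1)}$
sublattices of rank two of $L^*$, each having a reduced basis $z_1,z_2$ of norm
$B^{O(1)}$. Write $z=x_1z_1+x_2z_2$. There are $O(R)$ choices for $x_2$. By
Lemma~\ref{dioph} we have $|\omega\cdot z|\le4$ and
$|\omega\cdot z_1|\ge B^{-O(1)}$, which leaves $B^{O(1)}$ choices for $x_1$.
Thus at most $HB^{O(1)}$ exceptional vectors occur. Each has
$\tilde\nu(z)\le1/N$, so they contribute $\ll B^{O(1)}/(HN)\le1/N$.

\smallskip
\noindent ii) {\it Short vectors.} There are $B^{O(1)}$ vectors $z$ with
$|z|\le B^{b+p+2}$. For them $\psi\ll1/H$, by (6.1). They too contribute
$O(1/N)$.

\smallskip
\noindent iii) {\it The remaining vectors.} Let $h=h(w_0)$ be orthogonal to
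$\hat z$. By (2.1) the vector $h-\bar h$ is constant, so that
$\bar h\cdot z=O(R)$. By (2.2) we have $|\bar h/|h|-h^*|\le\eta/10$. Hence
$|h^*\cdot z|\le\eta|z|/10+O(B^{p+1})$, and for large $B$ the remaining vectors
belong to
$$
\cN'=\{z\in L^*:B^{b+p+2}<|z|\le R,\ |h^*\cdot z|\le\eta|z|/4\}.
$$
By (6.1) it now suffices to prove that
$$
\sum_{q\ge1}qS_q\ll\frac1M,\qquad\text{where }\
S_q=\sum_{z\in\cN'\cap qL^*}\frac{\tilde\nu(z)}{|z|}.\leqno{(6.2)}
$$
Only the values $q\ll R$ occur in this sum.

Suppose first that $q\le B^f$. Apply Lemmas~\ref{dioph}(iii) and~\ref{sep} to
$w_1$, with a ball of radius $\asymp B^b$ containing $E(w_1)$. Since
$\card E(w_1)=B^{b\delta+o(1)}$ and $b(\delta-1)>2f$, every coset of $qL^*$ has
$\mu_1$-measure
$$
\ll q^{-2-2\kappa}+q^{-1-\kappa}B^{-b(\delta-1)+o(1)}\ll q^{-2-2\kappa}.
$$
The same bound then holds for $\tilde\mu_1$. Now
$\tilde\nu=\tilde\mu_1*\tilde\nu'$, and the support of $\tilde\mu_1$ has
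diameter $O(B^b)$. So if $y+z'\in\cN'$ for one point $y$ of this support, then
for all its points $y'$ we have $y'+z'\in\cN$ and $|y'+z'|\asymp|y+z'|$. For each
fixed $z'$ it follows that
$$
\sum_{y\,:\,y+z'\in\cN'\cap qL^*}\frac{\tilde\mu_1(y)}{|y+z'|}
\ll q^{-2-2\kappa}\sum_{y'\,:\,y'+z'\in\cN}\frac{\tilde\mu_1(y')}{|y'+z'|}.
$$
Integrating over $z'$ gives $S_q\ll q^{-2-2\kappa}I(\nu)$. By (5.1), these
values of $q$ contribute $O(1/M)$ to (6.2).

Suppose next that $q>B^f$. For fixed $v$, apply Lemmas~\ref{dioph}(iii)
and~\ref{sep} to the set $E(w)\cap(v+qL^*)$, and bound the mass of each of its
points by $\|\nu\|_\infty$. Let $x$ run over the $O(\log B)$ dyadic values with
$q^{1+\kappa}\ll x\ll R$. Using (5.1) and (5.2) we obtain
$$
\begin{aligned}
S_q&\ll\sum_x\frac{\|\nu\|_\infty}x\int
\Big(\frac{\card(E(w)\cap U(v,2x))}{q^{2+2\kappa}}+\frac x{q^{1+\kappa}}\Big)
d\nu(v)\\
&\ll\Big(\frac{B^{2p+1}}{q^{2+2\kappa}}+\frac1{Hq^{1+\kappa}}\Big)
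\frac{\log B}M.
\end{aligned}
$$
These values of $q$ therefore contribute to (6.2) at most a constant times
$$
\Big(B^{2p+1-2\kappa f}+\frac{R^{1-\kappa}}H\Big)\frac{\log B}M
\le\Big(\frac{\log B}B+\frac{B^{p+2}}{H^\kappa}\Big)\frac1M\ll\frac1M.
$$
This proves (6.2), and with it the proposition. \qed

\medskip

We can now prove Theorem~\ref{estimate}. Let $w_0\in W(H)$ be the initial loop
of the path of $\lambda$, and let $\lambda'\in\Delta$ be proportional to
$A_{w_0}^{-1}\lambda$. We construct $w$ and $\nu$ from $\lambda'$. By (2.3) the
joint law of $(w_0,\lambda')$ is comparable to the product law.
Lemma~\ref{stop}, Proposition~\ref{collide} and Markov's inequality show that,
for most $\lambda$,
$$
(\nu\otimes\nu)\{(v,v'):h(w_0)\cdot\hat v=h(w_0)\cdot\hat v'\}\ll1/N.
$$
By the Cauchy--Schwarz inequality, the set $Y$ of the integers
$h(w_0)\cdot\hat v$, $v\in E(w)$, has $\gg N$ elements.

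Consider the tower labelled $1$ at the end of the loop $w_0w$. For most
$\lambda$ its height $N_1$ is $\asymp N$. By (2.3), its base is for most
$\lambda$ a proportion $\gg1$ of $I^{w_0w}$, so that its floors have length
$\gg1/N$. If $u$ is a proper prefix of $\sigma_w(1)$, then the floor numbered
$h(w_0)\cdot[u]$ is contained in $I^{w_0}$. Thus every element of $Y$ is a
difference $r-r'$ of the numbers of two floors contained in $I^{w_0}$.

Suppose that $x$ and $y$ lie in floors $i$ and $i'$ of this tower, with
$i-i'=r-r'$. Put $k=r-i=r'-i'$. Then $|k|<N_1$, and both $T^kx$ and $T^ky$
belong to $I^{w_0}$. There are at least $\frac14(\card Y)^2\gg N^2$ pairs
$(i,i')$ with $i-i'\in Y$, so these points $(x,y)$ form a set of measure
$\gg1$. Its inverse image under $(T\times T)^{2N_1}$ has the same measure. Each
pair in that inverse image enters $I^{w_0}\times I^{w_0}$ at some time between
$N_1$ and $3N_1$. Finally, $|I^{w_0}|\ll1/H\le N^{-s}/B$. Since $N$ is a fixed
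power of the real parameter $B$, all large values of $N$ are covered, and the
theorem is proved. \qed

\section{Proofs of the main theorems}

\subsection{Proof of Theorem~\ref{thm1}}

Assertion (1.1) is contained in Proposition~\ref{delta}. By monotonicity in $s$
it suffices to prove (1.2) for each fixed $s>0$.

Suppose first that $s<1-1/\delta$. Apply Theorem~\ref{estimate} with an
exponent $s'$ strictly between $s$ and $1-1/\delta$, and with integers $N$. The
set of $\lambda$ for which its conclusion holds for infinitely many $N$ has
measure at least $1-\varepsilon$. For such $\lambda$, the pairs belonging to
infinitely many of the corresponding sets have measure at least $c$, and they
satisfy
$$
\liminf_{n\to\infty}n^s|T^nx-T^ny|=0.\leqno{(7.1)}
$$
As $\varepsilon$ is arbitrary, the set defined by (7.1) has positive measure for
almost every $\lambda$. This set is invariant under $T\times T$. The theorem of
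Avila and Forni \cite{AF} states that $T_{\lambda,\pi}$ is weakly mixing for
almost every $\lambda$ whenever $\pi$ is irreducible and not a rotation, as is
the case when $g\ge2$. Then $T\times T$ is ergodic, and (7.1) holds almost
everywhere.

Suppose now that $s>1-1/\delta$. We use the fact, already exploited in
\cite{BC}, that two orbits can change their distance only when they are
separated by a discontinuity. Fix $t$ with $1-1/\delta<t<\min(s,1)$, and put
$j=\lfloor tn\rfloor$. Let $\varepsilon_n$ be the smallest width of the towers
of $w_{0,j}$, and $N_n$ the smallest height of the towers of $w_{0,n}$. As
$A_{a_{j+1}}$ is positive, $\varepsilon_n$ lies between the lengths of
$I^{w_{0,j+1}}$ and $I^{w_{0,j}}$. Almost surely, therefore,
$$
\varepsilon_n=e^{-t\chi n+o(n)},\qquad N_n=e^{\chi n+o(n)}.
$$
Let $G_n$ be the set of pairs such that $|x-y|\ge\varepsilon_n$ and
$|T^kx-T^ky|<\varepsilon_n$ for some $k$ with $1\le k\le N_n$.

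Take $(x,y)\in G_n$, and the least such $k$. Then $T^{k-1}x$ and $T^{k-1}y$ lie
in different intervals $I_\alpha$. So $T^kx$ and $T^ky$ are both within
$\varepsilon_n$ of an endpoint of one of the intervals $TI_\alpha$. They thus
belong to a fixed family of $O(1)$ floors of the towers of $w_{0,j}$.

Let $F(x)$ be the number of the floor containing $x$ in the towers of
$w_{0,n}$. If $x'$ lies in a floor numbered $r$ of a tower of $w_{0,j}$, then
$F(x')\in r+h(w_{0,j})\cdot\cP(w_{j,n})$. Since $k\le N_n$, the integer
$F(x)+k-F(T^kx)$ is either $0$ or one of the $d$ heights $h_\alpha(w_{0,n})$,
and likewise for $y$. Hence $F(x)-F(y)$ belongs to a fixed union of $O(1)$
translates of $h(w_{0,j})\cdot\cD(w_{j,n})$. Each level set of $F$ has measure
at most $|I^{w_{0,n}}|$. By Proposition~\ref{delta} the measure of $G_n$ is
therefore
$$
\ll\frac{\card\cD(w_{j,n})}{\|w_{0,n}\|}\le e^{(\delta(1-t)-1)\chi n+o(n)}.
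$$
This is summable, since $\delta(1-t)<1$. So almost every pair satisfies
$|T^kx-T^ky|\ge\varepsilon_n$ for all large $n$ and all $k$ with
$1\le k\le N_n$. For $N_{n-1}<k\le N_n$ this gives
$k^s|T^kx-T^ky|\ge e^{(s-t)\chi n+o(n)}$, which tends to infinity. \qed

\subsection{Proof of Theorem~\ref{thm2}}

The bounds in terms of the $\theta_i$ follow from Corollary~\ref{lower} and
Lemma~\ref{osel}(i). It remains to show that $\delta<2$. Put
$\Phi(w)=\card\cD(w)/\|w\|^2$. By (2.4) there is a constant $C\ge1$ such that
$$
\Phi(w)\le C\quad\text{and}\quad\Phi(ww')\le C\,\Phi(w)\Phi(w')
$$
for all admissible loops $w,w'$.

Let $\alpha$ be the last letter of the top row of $\pi$. The substitution of
$\ell_t^{\,k}$ sends some letters $\beta$ to $\beta\alpha^k$ and fixes the
others, so that $\card\cD(\ell_t^{\,k})\ll k$. The admissible loop
$u=\ell_t^{\,k}\gamma$ therefore satisfies $\card\cD(u)\ll k$ and $\|u\|\ge k$.
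Fix $k$ so large that $C^3\Phi(u)\le1/2$.

By the ergodic theorem there is $c>0$ such that almost surely, for large $n$,
the loop $w_{0,n}$ contains $r\ge cn$ disjoint copies of $u$, each made of
consecutive return loops. Cutting $w_{0,n}$ at their ends gives at most $2r+1$
admissible pieces, whence
$$
\Phi(w_{0,n})\le C\,(C^3\Phi(u))^r\le C\,2^{-cn}.
$$
Since $\Phi(w_{0,n})=e^{(\delta-2)\chi n+o(n)}$, we conclude that $\delta<2$.
\qed

\begin{thebibliography}{99}

\bibitem{AF} A. Avila and G. Forni,
{\it Weak mixing for interval exchange transformations and translation flows},
Ann. of Math. {\bf 165} (2007), 637--664.

\bibitem{AFS} A. Avila, G. Forni and P. Safaee,
{\it Quantitative weak mixing for interval exchange transformations},
Geom. Funct. Anal. {\bf 33} (2023), 1--56.

\bibitem{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz,
{\it Exponential mixing for the Teichm\"uller flow},
Publ. Math. IH\'ES {\bf 104} (2006), 143--211.

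\bibitem{Ba} M. Bainbridge,
{\it Euler characteristics of Teichm\"uller curves in genus two},
Geom. Topol. {\bf 11} (2007), 1887--2073.

\bibitem{BC} M. Boshernitzan and J. Chaika,
{\it Diophantine properties of IETs and general systems: quantitative
proximality and connectivity}, Invent. Math. {\bf 192} (2013), 375--412.

\bibitem{Ch} J. Chaika,
{\it Shrinking targets for IETs: extending a theorem of Kurzweil},
Geom. Funct. Anal. {\bf 21} (2011), 1020--1042.

\bibitem{EKMZ} A. Eskin, M. Kontsevich, M. M\"oller and A. Zorich,
{\it Lower bounds for Lyapunov exponents of flat bundles on curves},
Geom. Topol. {\bf 22} (2018), 2299--2338.

\bibitem{Fo} G. Forni,
{\it Deviation of ergodic averages for area-preserving flows on surfaces of
higher genus}, Ann. of Math. {\bf 155} (2002), 1--103.

\bibitem{Ka} R. Kaufman,
{\it On Hausdorff dimension of projections},
Mathematika {\bf 15} (1968), 153--155.

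\bibitem{KSS} R. Kenyon, L. Sadun and B. Solomyak,
{\it Topological mixing for substitutions on two letters},
Ergodic Theory Dynam. Systems {\bf 25} (2005), 1919--1934.

\bibitem{KM} D. H. Kim and S. Marmi,
{\it The recurrence time for interval exchange maps},
Nonlinearity {\bf 21} (2008), 2201--2210.

\bibitem{Ma} L. Marchese,
{\it The Khinchin theorem for interval-exchange transformations},
J. Mod. Dyn. {\bf 5} (2011), 123--183.

\bibitem{VeA} W. A. Veech,
{\it Gauss measures for transformations on the space of interval exchange
maps}, Ann. of Math. {\bf 115} (1982), 201--242.

\bibitem{VeB} W. A. Veech,
{\it The Teichm\"uller geodesic flow},
Ann. of Math. {\bf 124} (1986), 441--530.

\bibitem{Yo} J.-C. Yoccoz,
{\it Interval exchange maps and translation surfaces}, in Homogeneous flows,
moduli spaces and arithmetic, Clay Math. Proc. 10, Amer. Math. Soc., 2010,
1--69.

\bibitem{Zo} A. Zorich,
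{\it Deviation for interval exchange transformations},
Ergodic Theory Dynam. Systems {\bf 17} (1997), 1477--1499.

\end{thebibliography}
\end{document}
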